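\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{warning}[theorem]{Warning}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Av}{\mathbb{E}}
\newcommand{\HE}{\operatorname{HE}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\hot}{\mathbin{\hat{\otimes}}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\PP}{\mathcal{P}}

\title{The entire cyclic cohomology of $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

The main result of this article is the computation of the entire cyclic cohomology of all $C^*$-algebras. Let $\Tr(A)$ be the Banach space of bounded traces on $A$, that is, of bounded linear functionals with $\tau(ab)=\tau(ba)$. Such a trace is an entire cocycle concentrated in degree zero.

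\begin{theorem}\label{the:main}
Let $A$ be any $C^*$-algebra. Then the natural map $\Tr(A)\to\HE^0(A)$ is an isomorphism, and $\HE^1(A)=0$.
\end{theorem}

Connes \cite{Connes} introduced entire cyclic cohomology to accommodate cocycles of infinite dimension. Khalkhali \cite{Khalkhali} showed that an amenable Banach algebra has no such cocycles beyond its traces. This gives Theorem~\ref{the:main} for nuclear $C^*$-algebras \cite{Haagerup83}. It is the reason why Meyer \cite[Section 3.4]{Meyer} replaces bounded by precompact sets in the growth condition when he constructs a Chern--Connes character on $K$-homology. The method of Christensen and Sinclair \cite{CS} applies to $C^*$-algebras without bounded traces.

For non-nuclear algebras with traces one might expect a richer answer. Bounded group cocycles on $\Gamma$ give entire cocycles on $\ell^1(\Gamma)$, and free groups have a large bounded cohomology. As far as we know, $\HE^*(A)$ has not been computed before for the reduced $C^*$-algebra of a non-abelian free group or for a factor of type $\mathrm{II}_1$. Theorem~\ref{the:main} gives $\HE^0=\C$ and $\HE^1=0$ in both cases. The same holds for $C^*_r(\Gamma)$ whenever $\Gamma$ has trivial amenable radical, because this algebra has a unique tracial state \cite{BKKO}. Thus the change of bornology in \cite{Meyer} is needed for all $C^*$-algebras alike. We do not treat the homology theory or the bivariant theory.

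It would not be enough to find Hochschild primitives one degree at a time. To move an entire cocycle from degree $2n$ to degree zero in this way, we would have to take $n$ primitives in succession, and their bounds would multiply. Even bounds that grow linearly with the degree would destroy the growth condition. We therefore use a single operation of norm one that acts in all degrees at once. If $\psi$ is a bounded $m$-linear form and $\nu$ is a probability measure on unitaries, let
\begin{equation}\label{eq:average}
\psi_\nu(a_1,\dots,a_m):=\int\psi(s_1a_1s_2^*,\,s_2a_2s_3^*,\,\dots,\,s_ma_ms_1^*)\,d\nu(s_1)\cdots d\nu(s_m).
\end{equation}
We call $\psi$ \emph{tracial} iff $\psi(a_1,\dots,a_m)=\tau(a_1\cdots a_m)$ for some bounded trace $\tau$.

\begin{theorem}\label{the:Dixmier}
Let $M$ be a von Neumann algebra of type $\mathrm{II}_1$. Let $\Prob$ be the set of countably supported probability measures on its unitary group. There is a state $\vartheta$ on $\ell^\infty(\Prob)$ such that the form
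\[
\psi_\vartheta(a_1,\dots,a_m):=\vartheta\bigl(\nu\mapsto\psi_\nu(a_1,\dots,a_m)\bigr)
\]
is tracial for all $m\ge1$ and all bounded $m$-linear forms $\psi$ on $M$.
\end{theorem}

For $m=1$ this is Dixmier's approximation theorem. The case $m=2$ is a form of double ergodicity, close to results of Kaimanovich \cite{Kaimanovich} and of Das and Peterson \cite{DP}. The new part is $m\ge3$, where Grothendieck's inequality is no longer available. No amenability, normality or complete boundedness is assumed.

In Section~\ref{sec:averaging}, we show that averaging does not change the class of an entire cocycle. Section~\ref{sec:Liouville} contains the main work. It proves that a form is tracial if it is harmonic for a suitable random walk on the unitary group. See Section~\ref{sec:outline} for an outline. Harmonic maps for such walks also occur in the recent proof of the Kadison--Ringrose conjecture \cite{OpenAI}. There the maps take values in the algebra, and it suffices to average one variable. This fails for scalar forms (Warning~\ref{war:one}), and we use no result of \cite{OpenAI}. Section~\ref{sec:main} derives the two theorems above. The random walk is constructed in Appendix~\ref{app:measure}.

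\section{Averaging entire cocycles}\label{sec:averaging}

\subsection{Basic definitions}

A \emph{form} on a Banach algebra $A$ is a bounded $m$-linear map $A^m\to\C$ with $m\ge1$. We use the complex of \cite[Section 3.2.6]{Meyer}. Thus $\Omega^0A=A$ and $\Omega^nA=A^{\hot(n+1)}\oplus A^{\hot n}$ for $n\ge1$. An \emph{entire cochain} is a sequence of bounded linear maps $\phi_n\colon\Omega^nA\to\C$ with
\[
\sup_n\,C^n\,[n/2]!\,\|\phi_n\|<\infty\qquad\text{for all }C>0.
\]
The boundary is composition with $b+B$, and the cohomology is $\HE^*(A)$. It is functorial for bounded homomorphisms, unital or not.

A cochain is a family of forms, which we call its \emph{components}. The operators $b$ and $B$ are built from two \emph{elementary operations}: multiplying two cyclically adjacent tensor factors, and permuting the factors cyclically. Hence a contractive linear operation on forms that commutes with the elementary operations defines a chain map on entire cochains.

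We need the following known facts.
\begin{itemize}
\item[(E1)] Smoothly homotopic bounded homomorphisms induce the same map on $\HE^*$ \cite[Section 3.2.3]{Meyer}.
\item[(E2)] Restriction is an isomorphism $\HE^*(A_1\oplus A_2)\cong\HE^*(A_1)\oplus\HE^*(A_2)$. This is a special case of excision \cite[Section 3.3]{Meyer}.
\item[(E3)] The projection of the entire chain complex of $\C$ onto its degree zero part is a bounded homotopy equivalence \cite[Sections 3.2.4 and 3.2.6]{Meyer}.
\item[(E4)]  Theorem~\ref{the:main} holds for nuclear $C^*$-algebras \cite{Khalkhali,Haagerup83}.
\end{itemize}

\begin{lemma}\label{lem:normal}
Each form on a $C^*$-algebra $A$ has a unique separately normal extension to $A^{**}$, of the same norm. This defines a chain map from entire cochains on $A$ to entire cochains on $A^{**}$.
\end{lemma}

\begin{proof}
The first assertion is \cite[Theorem 2.3]{JKR}, applied in the universal representation. By uniqueness, extension commutes with the elementary operations.
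\end{proof}

\begin{lemma}\label{lem:tracial}
Let $A$ be unital. An entire cocycle with tracial components is cohomologous to a bounded trace if it is even, and to zero if it is odd.
\end{lemma}

\begin{proof}
The form $\tau(a_1\cdots a_m)$ has norm $\|\tau\|$, and the elementary operations do not change $\tau$. Hence the cochains with tracial components form a subcomplex. It is isomorphic to the complex of bounded linear maps from the entire chain complex of $\C$ to $\Tr(A)$. Now apply (E3).
\end{proof}

\subsection{Averages and homotopies}

Let $A$ be a unital $C^*$-algebra. In this subsection, $\Prob$ denotes the countably supported probability measures on the set $I$ of all isometries in $A$. We define $\psi_\nu$ and $\psi_\vartheta$ as in the introduction and apply these operations to cochains componentwise.

\begin{proposition}\label{pro:homotopy}
Let $\phi$ be an entire cocycle on $A$ and let $\vartheta$ be a state on $\ell^\infty(\Prob)$. Then $\phi_\vartheta$ is an entire cocycle cohomologous to $\phi$.
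\end{proposition}

\begin{proof}
Let $D$ be the space of matrices $k=(k_{st})_{s,t\in I}$ over $A$ for which
\[
\|k\|:=\sum_s\sup_t\|k_{st}\|<\infty .
\]
It is a Banach algebra under matrix multiplication. The maps
\[
\operatorname{tr}\colon D^{\hot m}\to A^{\hot m},\qquad
k^1\otimes\dots\otimes k^m\mapsto\sum k^1_{s_1s_2}\otimes k^2_{s_2s_3}\otimes\dots\otimes k^m_{s_ms_1},
\]
are contractive and commute with the elementary operations. For $\nu\in\Prob$, put $h_\nu(a)_{st}:=\nu(s)\,sat^*$. Since $t^*t=1$, this is a contractive homomorphism $A\to D$. It depends affinely on $\nu$, and $h_\nu^*(\psi\circ\operatorname{tr})=\psi_\nu$.

Let $\mathcal D:=\ell^\infty(\Prob,D)$. Applying $\phi\circ\operatorname{tr}$ in each coordinate and then applying $\vartheta$, we get an entire cocycle $\tilde\phi$ on $\mathcal D$. The homomorphisms
\[
H_t\colon A\to\mathcal D,\qquad H_t(a):=\bigl(h_{(1-t)\delta_1+t\nu}(a)\bigr)_{\nu\in\Prob},\qquad t\in[0,1],
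\]
are affine in $t$ and therefore form a smooth homotopy. We have $H_0^*\tilde\phi=\phi$ and $H_1^*\tilde\phi=\phi_\vartheta$. The assertion follows from (E1).
\end{proof}

\section{Harmonic forms}\label{sec:Liouville}

We base this section on three axioms for a random walk. They are verified for algebras of type $\mathrm{II}_1$ in Appendix~\ref{app:measure}.

\begin{definition}\label{def:system}
An \emph{averaging system} $(R,Z,E,\mu)$ consists of a unital $C^*$-algebra $R$, a unital $C^*$-subalgebra $Z$ of its centre, a conditional expectation $E\colon R\to Z$ with $E(ab)=E(ba)$, and a countably supported probability measure $\mu$ on the unitary group $U(R)$. We require the following, with limits in norm for $j\to\infty$.
\begin{itemize}
\item[(M1)] The measure $\mu$ is invariant under $s\mapsto s^*$, its support spans a dense subspace of $R$, and $\|\mu^{*(j+1)}-\mu^{*j}\|_1\to0$.
\item[(M2)] $\int sas^*\,d\mu^{*j}(s)\to E(a)$ for all $a\in R$.
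\item[(M3)] $\int E(sa)\,s^*\,d\mu^{*j}(s)\to0$ for all $a\in R$.
\end{itemize}
\end{definition}

A form $\psi$ on $R$ is \emph{central} iff moving a factor $z\in Z$ from one argument to another does not change its value. It is \emph{harmonic} iff
\begin{equation}\label{eq:harmonic}
\int\psi(\dots,a_is^*,sa_{i+1},\dots)\,d\mu(s)=\psi(\dots,a_i,a_{i+1},\dots)
\end{equation}
for all $i$ modulo $m$. For $m=1$ this means $\int\psi(sas^*)\,d\mu(s)=\psi(a)$. By (M2), a form is tracial iff
\[
\psi(a_1,\dots,a_m)=\psi\bigl(E(a_1\cdots a_m),1,\dots,1\bigr).
\]

Fix a free ultrafilter $\omega$ on $\mathbb N$. For a bounded function $f$ on $U(R)$, let
\[
\Av_sf(s):=\lim_{j\to\omega}\int f\,d\mu^{*j}.
\]
By (M1), this mean is symmetric and invariant under convolution with $\mu$. For the same reason, the pointwise limit $\lim_{j\to\omega}\psi_{\mu^{*j}}$ is harmonic for every form $\psi$. It is central if $\psi$ is, and it equals $\psi$ if $\psi$ is harmonic.

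\begin{theorem}[Liouville Theorem]\label{the:Liouville}
In any averaging system, all central harmonic forms are tracial.
\end{theorem}

\begin{warning}\label{war:one}
Equation \eqref{eq:harmonic} for a single $i$ does not allow us to move elements from $a_i$ to $a_{i+1}$. Let $f$ be a non-constant bounded left harmonic function on a free group. Then $\psi(x,y)=\sum_gf(g)\,x(g^{-1})\,y(g)$ is a form on the reduced group $C^*$-algebra. It satisfies \eqref{eq:harmonic} for $i=1$, but $\psi(x,y)\ne\psi(xy,1)$ in general. The proof has to go around the whole cycle of arguments.
\end{warning}

\subsection{Outline of the proof}\label{sec:outline}

We use induction on the number $m$ of arguments, for all averaging systems simultaneously. The cases $m\le2$ are treated directly. For $m\ge3$, we study a harmonic form $\Phi$ on alternating tuples $(x,W,W^*,W,W^*,\dots)$ with unitary $W$.

We let $W$ perform a Brownian motion in the unitary group, modelled on free unitary Brownian motion \cite{Biane}. Its generator inserts $s$ and $s^*$ in two places and averages over $s$. Such an insertion cuts the cycle of arguments into two cycles, and the induction hypothesis computes its effect. The evolution is therefore governed by a finite triangular matrix.

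Next we interrupt the motion $N$ times. Each time, we multiply $W$ by a fixed unitary $V$ and $x$ by $1+i\epsilon g$, where $g=g^*$, $\|g\|\le1$ and $E(g)=0$. As in a Riesz product, norms grow at most by the factor $(1+\epsilon^2)^{N/2}$. But the value of $\Phi$ changes by $iN\epsilon\Delta$, where $\Delta$ is $\Phi(g,V,V^*,\dots)$ plus terms of lower degree in $V$. The choice $\epsilon=N^{-1/2}$ forces $\Delta=0$.

Finally, we polarize this identity with matrix units, as in the comparison of cyclic and Lie algebra homology \cite{LQ}. This expresses the form through forms with fewer arguments and closes the induction.

\subsection{Linear and bilinear forms}

\begin{lemma}\label{lem:bilinear}
Theorem~\ref{the:Liouville} holds for $m\le2$.
\end{lemma}

\begin{proof}
The case $m=1$ is (M2). Let $\psi$ be a harmonic bilinear form with $\|\psi\|\le1$. By the Grothendieck inequality \cite{Haagerup85}, there are states $f_1,\dots,f_4$ with
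\[
|\psi(x,y)|^2\le\bigl(f_1(x^*x)+f_2(xx^*)\bigr)\bigl(f_3(y^*y)+f_4(yy^*)\bigr).
\]
Apply this under the integral in $\psi=\psi_{\mu^{*j}}$ and use (M2). We get
\[
|\psi(x,y)|\le2\,\tau(x^*x)^{1/2}\|y\|,\qquad\tau:=\tfrac12(f_1+f_2)\circ E.
\]
Hence $F(W):=\psi(\,\cdot\,W,W^*)$ is a bounded function from $U(R)$ to the Hilbert space $L^2(R,\tau)^*$. The two equations \eqref{eq:harmonic} give
\[
F(W)=\int F(Wv)\,d\mu(v),\qquad F(W)(x)=\int F(wW)(wxw^*)\,d\mu^{*j}(w).
\]
Let $e_j:=\int\|F\|^2\,d\mu^{*j}$. Conjugation is isometric on $L^2(R,\tau)$. So the second equation, followed by the first, yields
\[
\int\|F(v)-F(1)\|^2\,d\mu(v)\le\iint\|F(wv)-F(w)\|^2\,d\mu(v)\,d\mu^{*j}(w)=e_{j+1}-e_j.
\]
Since $(e_j)$ is bounded, the left hand side vanishes. Thus $\psi(xv,v^*)=\psi(x,1)$ for all $v$ in the support of $\mu$. By (M1), $\psi(x,y)=\psi(xy,1)$ for all $x,y$. The linear form $\psi(\,\cdot\,,1)$ is harmonic and hence a trace.
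\end{proof}

From now on, $m\ge3$, and Theorem~\ref{the:Liouville} is assumed for forms with fewer than $m$ arguments. In Sections \ref{sec:chords}--\ref{sec:identity}, we fix an averaging system and a central harmonic $m$-linear form $\Phi$. Let $p:=[m/2]$.

\subsection{Chords}\label{sec:chords}

A \emph{word} is a cyclic sequence of elements of $R$ and of exactly $m$ bars, labelled in cyclic order. The bars cut it into $m$ pieces. Let $\Phi[w]$ be the value of $\Phi$ on the products of these pieces, an empty product being $1$. For example, $\Phi[ab|c||]=\Phi(ab,c,1)$.

If $\alpha$ is a segment of a word, then $E(\alpha)$ means $E$ of the product of its elements. Let $\alpha^\circ$ be the segment obtained from $\alpha$ by deleting everything except the bars.

\begin{lemma}\label{lem:chord}
Let $\alpha\beta$ be a word.
\begin{enumerate}
\item[(i)] If $\alpha$ has at most one bar, then $\Av_s\Phi[s\alpha s^*\beta]=\Phi[E(\alpha)\,\alpha^\circ\beta]$.
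\item[(ii)] If $\alpha$ and $\beta$ both have at least two bars, then $\Av_s\Phi[s\alpha s^*\beta]=f\bigl(E(\alpha)E(\beta)\bigr)$. Here $f\in Z^*$ depends only on which bars lie in $\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\alpha$ has no bar, use (M2). Otherwise write $\alpha=a_0|\cdots|a_k$ with $1\le k\le m-2$. For fixed $\beta$,
\[
\psi(a_0,\dots,a_k):=\Av_s\Phi[s\alpha s^*\beta]
\]
is a central form. It satisfies \eqref{eq:harmonic} at the bars of $\alpha$ because $\Phi$ does. It satisfies \eqref{eq:harmonic} between $a_k$ and $a_0$ because $\Av_s$ is invariant under $s\mapsto sv$, averaged over $d\mu(v)$. Since $k+1<m$, the form $\psi$ is tracial. That is,
\[
\Av_s\Phi[s\alpha s^*\beta]=\Av_s\Phi[E(\alpha)\,s\alpha^\circ s^*\beta].
\]
If $k=1$, then $s$ and $s^*$ disappear by \eqref{eq:harmonic}, and we get (i). If $k\ge2$, we apply the same argument to $s^*\beta s$. This gives (ii) with $f(z)=\Av_s\Phi[z\,s\alpha^\circ s^*\beta^\circ]$.
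\end{proof}

Since $\Av_s$ is symmetric, the roles of $\alpha$ and $\beta$ may be exchanged. Since $m\ge3$, at most one of them has fewer than two bars.

\subsection{A contraction semigroup}

Let $\FF$ be the Banach space of central $(2p+1)$-linear forms on $R$. Let $\PP$ be the space of functions
\[
G(x,W)=\Lambda(x,W,W^*,\dots,W,W^*),\qquad x\in R,\ W\in U(R),\ \Lambda\in\FF.
\]
It is a quotient of $\FF$ by a closed subspace. The symbol $\|G\|$ always denotes the supremum of $|G(x,W)|$ over $\|x\|\le1$ and all $W$. For $u\in U(R)$ and $c\in R$, define
\begin{gather*}
(L_uG)(x,W):=G(uxu^*,uW),\qquad(K_cG)(x,W):=G(cx,W),\\
(QG)(x,W):=G(E(x),W).
\end{gather*}
These operators come from bounded operators on $\FF$; for instance,
\[
(L_u\Lambda)(x,y_1,y_2,\dots)=\Lambda(uxu^*,uy_1,y_2u^*,uy_3,y_4u^*,\dots).
\]
The $L_u$ are isometric, $\|K_c\|\le\|c\|$, and $Q$ is a contractive projection commuting with all $L_u$. Let $\EE:=Q\PP$.

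For self-adjoint $h$, let $\partial_h$ be the derivative of $L_{\exp(ith)}$ at $t=0$. It is a bounded operator on $\FF$. Define
\[
\LL:=\tfrac12\,\Av_s\bigl(\partial_{\operatorname{Re}s}^2+\partial_{\operatorname{Im}s}^2\bigr),\qquad P_t:=\exp(t\LL),
\]
where $\Av_s$ is applied to the values of the forms. These operators descend to $\PP$ and commute with $Q$.

\begin{lemma}\label{lem:contraction}
$P_t$ is a contraction on $\PP$ for all $t\ge0$.
\end{lemma}

\begin{proof}
Let $T_t$ be the $\Av_s$-mean of the average of the four operators $L_{\exp(\pm ith)}$ with $h\in\{\operatorname{Re}s,\operatorname{Im}s\}$. It is a contraction on $\FF$ and on $\PP$. Taylor's formula gives $T_t=1+\frac{t^2}2\LL+O(t^4)$ in the operator norm of $\FF$. Hence $P_t=\lim_{N\to\infty}(T_{\sqrt{2t/N}})^N$.
\end{proof}

To compute $\LL$, we regard $x$ and $Y:=W|W^*$ as \emph{blocks}. The operator $L_u$ replaces each block $\gamma$ by $u\gamma u^*$. Let $G$ be given by a multilinear expression in $r$ blocks. The $2r$ ends of these blocks are called \emph{sites}, and an unordered pair of distinct sites is a \emph{chord}. The sign of a chord is $+$ if it consists of a left end and a right end, and $-$ otherwise. For a chord $\chi$, we obtain $C_\chi G$ by inserting $s$ and $s^*$ at its two sites and applying $\Av_s$. The sums over $h\in\{\operatorname{Re}s,\operatorname{Im}s\}$ satisfy $\sum h^2=1$ and $\sum h\otimes h=\frac12(s\otimes s^*+s^*\otimes s)$. Hence the Leibniz rule gives
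\begin{equation}\label{eq:generator}
\LL G=-r\,G+\sum_\chi\operatorname{sign}(\chi)\,C_\chi G.
\end{equation}
A factor $E(x)$ is invariant under all $L_u$ and need not be counted as a block.

\begin{lemma}\label{lem:decay}
If $G\in\EE$ and $E(c)=0$, then $P_tK_cG=e^{-t}K_cP_tG$.
\end{lemma}

\begin{proof}
Write $K_cG=\Lambda(E(cx),W,W^*,\dots)$ and use \eqref{eq:generator}. The $Y$-blocks and the chords among their sites contribute $K_c\LL G$. The block $x$ contributes $-K_cG$. The chord around $x$ produces $E(cE(x))=0$ by (M2). A chord from a site of $x$ to a site of a $Y$-block produces a factor $E(sxc)$ or $E(scx)$, and $s^*$ in another argument. By centrality we can move this factor next to $s^*$, and the term vanishes by (M3). Thus $\LL K_c=K_c(\LL-1)$ on $\EE$. We exponentiate this relation.
\end{proof}

\subsection{The evolution of words}

Fix $V\in U(R)$ and $g\in R$ with $E(g)=0$. Put $c:=V^*gV$, so that $E(c)=0$.

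We now consider formal words made of $m$ bars, the letters $V,V^*,g$, at most one block $x$, and at most $p$ blocks $Y$. The bar inside a $Y$-block counts as one of the $m$ bars. The segments between cyclically consecutive blocks are the \emph{gaps}; they may be empty. If $w$ does not contain $x$, we agree to insert a factor $E(x)$ in $\Phi[w]$. With this convention, $\Phi[w]\in\PP$ for all such $w$: a missing $Y$-block can be supplied as a factor $E(WW^*)=1$. We extend $w\mapsto\Phi[w]$ linearly.

The \emph{base word} has $p$ blocks $Y$ and is
\[
w_0:=x|Y|Y|\cdots|Y|\quad\text{for odd }m,\qquad w_0:=xY|Y|\cdots|Y|\quad\text{for even }m.
\]
We use three classes of words.
\begin{itemize}
\item A \emph{neutral} word contains $x$, and the letters in each gap multiply to $1$.
\item A \emph{charged} word contains $x$. The letters in the gap preceding $x$ multiply to $c$, those in the other gaps to $1$.
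\item A \emph{reduced} word does not contain $x$. Either it has no blocks; or each gap has at least one bar, the letters in one gap multiply to $c$, and those in the other gaps multiply to $1$.
\end{itemize}

A chord cuts a word into two segments, each consisting of whole gaps and blocks. For a word $w$ with $r$ blocks, define
\begin{equation}\label{eq:ell}
\ell w:=-r\,w+\sum\operatorname{sign}(\chi)\,\alpha^\circ\beta.
\end{equation}
The sum runs over those chords $\chi$ that cut $w$ as $\alpha\beta$, where $\alpha$ has at most one bar and contains neither $x$ nor $g$. The operator $\ell$ preserves the linear span of each class. It does not depend on the values of $V$ and $g$.

\begin{lemma}\label{lem:remainder}
Let $\rho(w):=\LL\Phi[w]-\Phi[\ell w]$. Then $\rho(w)\in\EE$ for neutral $w$, $\rho(w)\in\EE+K_c\EE$ for charged $w$, and $\rho(w)=0$ for reduced $w$.
\end{lemma}

\begin{proof}
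Apply Lemma~\ref{lem:chord} to each term of \eqref{eq:generator}. The chords in \eqref{eq:ell} have $E(\alpha)=1$ and give $\Phi[\ell w]$. For every other chord, the result contains a factor $E(\gamma)$, where $\gamma$ is a segment containing $x$ or $g$. If $\gamma$ contains $g$ but not $x$, then $E(\gamma)=E(c)=0$. If $\gamma$ contains $x$, then $E(\gamma)$ is $E(x)$ or $E(cx)$, and the latter occurs only for charged words.
\end{proof}

Call a gap \emph{bare} iff it has no letters and at most one bar. Each term $\alpha^\circ\beta$ in \eqref{eq:ell} is shorter than $w$, unless $\alpha$ is a bare gap. Hence every word generates a finite dimensional $\ell$-invariant subspace. On it, $\ell$ is triangular, and the diagonal entry at $w$ is
\begin{equation}\label{eq:diagonal}
-(\text{number of gaps of $w$ that are not bare}).
\end{equation}
Indeed, there are as many gaps as blocks, and the chord around a gap has sign $+$.

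For a linear combination $h$ of words, let $h^V$ be obtained by replacing each block $\gamma$ by $V\gamma V^*$. Thus $L_V\Phi[h]=\Phi[h^V]$. A \emph{face} of $w_0$ is a word obtained by replacing at least one $Y$-block of $w_0$ by a bar.

\begin{lemma}\label{lem:neutral}
There is a linear combination $h$ of $w_0$ and its faces, with coefficient $1$ at $w_0$, such that $e^{t\ell}h^V\to h$ for $t\to\infty$.
\end{lemma}

\begin{proof}
Consider the span of the words obtained from $w_0^V$ and from the $w^V$, for faces $w$, by repeating the deletions in \eqref{eq:ell}. It contains $w_0$ and its faces. If one of these words has $q$ blocks $Y$ and only bare gaps, then $m\le2q+1$. So $q=p$ and the word is $w_0$. By \eqref{eq:diagonal}, $0$ is a simple eigenvalue of $\ell$, and all other eigenvalues are negative. Thus $e^{t\ell}$ converges to a projection $\Pi$ of rank one. Let $h:=\Pi w_0$.

The word $w_0$ and its faces span an invariant subspace, and $\ell w_0$ is a combination of faces. So $h$ has the stated form. The words with fewer than $p$ blocks $Y$ span an invariant subspace on which $\Pi=0$. Modulo this subspace, $\ell=\sum_\gamma(R_\gamma-1)$, where $R_\gamma$ deletes the letters in the gap $\gamma$. These are commuting idempotents, so that $e^{t\ell}w_0^V\to w_0$ modulo this subspace. Hence $\Pi h^V=\Pi w_0^V=h$.
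\end{proof}

\begin{example}
For $m=3$, we have $w_0=x|Y|$, $\ell w_0=x|||$ and $\ell(x|||)=-x|||$. Hence $\Phi[h]=\Phi(x,W,W^*)+\Phi(x,1,1)$.
\end{example}

Let $h'$ be obtained from $h^V$ by replacing $VxV^*$ by $gVxV^*$. Let $h''$ be obtained by replacing $VxV^*$ by $g$ instead. Then $h'$ is a combination of charged words, $h''$ is a combination of reduced words, and
\begin{equation}\label{eq:primes}
L_VK_g\Phi[h]=\Phi[h'],\qquad Q\Phi[h']=\Phi[h''].
\end{equation}

For $J\subset\{1,\dots,2p\}$, put $v_l:=V^{(-1)^{l-1}}$ if $l\in J$ and $v_l:=1$ otherwise. Define words without blocks by
\[
v_J:=g|v_1|v_2|\cdots|v_{2p}|\quad\text{for odd }m,\qquad v_J:=gv_1|v_2|\cdots|v_{2p}|\quad\text{for even }m,
\]
where the letters $1$ are omitted. Let $J_0:=\{1,\dots,2p\}$.

\begin{lemma}\label{lem:reduced}
For $t\to\infty$, $e^{t\ell}h''$ converges to a combination $\sum_J\beta_Jv_J$ over sets $J$ of even cardinality. The coefficients are independent of $V$ and $g$, and $\beta_{J_0}=1$.
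\end{lemma}

\begin{proof}
The gap containing $g$ is never bare. So \eqref{eq:diagonal} is negative for reduced words with blocks, whereas $\ell$ annihilates words without blocks. Hence $e^{t\ell}h''$ converges to a combination of words without blocks.

In a reduced word, each gap and each block has a bar. So the segments $\alpha$ in \eqref{eq:ell} are single blocks or single gaps with one bar. For the words that arise from $h''$, such a gap is bare or equal to $V^*|V$. Thus the letters $V^{\pm1}$ disappear in pairs, and the limit involves only $v_J$ with $|J|$ even.

The words with fewer than $2p$ letters $V^{\pm1}$ span an invariant subspace. It contains the contributions to $h''$ of all faces of $w_0$. Modulo this subspace, $\ell=\sum_\gamma(R'_\gamma-1)$, where $R'_\gamma$ replaces the block $\gamma$ by a bar. Therefore $e^{t\ell}h''\to v_{J_0}$ modulo this subspace.
\end{proof}

\subsection{The basic identity}\label{sec:identity}

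\begin{proposition}\label{pro:identity}
Let $V\in U(R)$, $g\in R$ and $E(g)=0$. Then
\begin{equation}\label{eq:identity}
\Delta:=\sum_J\beta_J\,\Phi[v_J]=0.
\end{equation}
\end{proposition}

\begin{proof}
Since $\Delta$ is linear in $g$, we may assume that $g=g^*$ and $\|g\|\le1$. Put
\[
H:=(1-Q)\Phi[h],\qquad S_t:=P_tL_V,\qquad S'_t:=P_tL_VK_g=P_tK_cL_V.
\]
We claim that, for $t\to\infty$,
\begin{equation}\label{eq:Jordan}
S_tH\to H,\qquad S'_tH\to\Delta,\qquad S_t\Delta=\Delta,\qquad S'_t\Delta\to0.
\end{equation}

By Lemma~\ref{lem:remainder}, $(1-Q)\LL\Phi[w]=(1-Q)\Phi[\ell w]$ for neutral $w$. Hence $S_tH=(1-Q)\Phi[e^{t\ell}h^V]$, and this converges to $H$ by Lemma~\ref{lem:neutral}.

By \eqref{eq:primes},
\[
S'_tH=P_t\Phi[h'']+(1-Q)P_t\Phi[h']-P_tK_cL_VQ\Phi[h].
\]
The first summand is $\Phi[e^{t\ell}h'']$ by Lemma~\ref{lem:remainder}, and it converges to $\Delta$ by Lemma~\ref{lem:reduced}. The third tends to $0$ by Lemma~\ref{lem:decay}. For the second, we use Duhamel's formula
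\[
P_t\Phi[h']=\Phi[e^{t\ell}h']+\int_0^tP_{t-u}\,\rho(e^{u\ell}h')\,du.
\]
The entries \eqref{eq:diagonal} are negative for all charged words, so $e^{u\ell}h'$ decays exponentially. On the finite dimensional space in which it moves, we can write $\rho=\rho_0+K_c\rho_1$ with linear maps $\rho_0,\rho_1$ into $\EE$. The operator $1-Q$ annihilates $P_{t-u}\rho_0$. By Lemmas \ref{lem:contraction} and \ref{lem:decay}, $P_{t-u}K_c$ has norm at most $e^{-(t-u)}$ on $\EE$. Hence the second summand tends to $0$ as well.

The function $\Delta$ belongs to $\EE$ and does not depend on $W$. So it is fixed by all $L_u$ and by $P_t$, and $S'_t\Delta=e^{-t}K_c\Delta$. This proves \eqref{eq:Jordan}.

For real $\epsilon$, the operator $S_t+i\epsilon S'_t=P_tL_VK_{1+i\epsilon g}$ has norm at most $\sqrt{1+\epsilon^2}$. For fixed $N$, \eqref{eq:Jordan} implies
\[
\lim_{t\to\infty}(S_t+i\epsilon S'_t)^NH=H+iN\epsilon\Delta.
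\]
Thus $N\epsilon\|\Delta\|\le\bigl(1+(1+\epsilon^2)^{N/2}\bigr)\|H\|$. With $\epsilon=N^{-1/2}$, we get $\sqrt N\,\|\Delta\|\le3\|H\|$ for all $N$. Hence $\Delta=0$.
\end{proof}

\subsection{Polarization}

We finish the induction step for Theorem~\ref{the:Liouville}. Let $\phi$ be a central harmonic $m$-linear form for an averaging system $(R,Z,E,\mu)$. Put $n:=m-1$.

Let $\Gamma_m\subset\mathbb M_m$ be the group of signed permutation matrices. It spans $\mathbb M_m$. Let $\tilde\mu$ be the law of $r\otimes s$, where $r$ is uniformly distributed in $\Gamma_m$ and $s$ is independent of $r$ with law $\mu$. Then $\tilde\mu^{*j}$ is the law of $r\otimes s$ with $s$ of law $\mu^{*j}$, for $j\ge1$. It follows that $(\mathbb M_m\otimes R,\,Z,\,\operatorname{tr}\otimes E,\,\tilde\mu)$ is an averaging system, where $\operatorname{tr}$ is the normalized trace. The form
\[
\Phi(X_0,\dots,X_n):=\sum_{i_0,\dots,i_n}\phi\bigl((X_0)_{i_0i_1},(X_1)_{i_1i_2},\dots,(X_n)_{i_ni_0}\bigr)
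\]
is central. It is harmonic because scalar matrices may be moved between adjacent arguments. Hence it satisfies \eqref{eq:identity}, which we evaluate at $x=1$.

Let $a_0,\dots,a_n\in R$, and index the matrix units by $0,\dots,n$. Put
\[
g:=e_{n0}\otimes a_0,\qquad b_j:=e_{j-1,j}\otimes a_j\quad(1\le j\le n).
\]
Then $(\operatorname{tr}\otimes E)(g)=0$. Substitute $e^X$ for $V$ and $e^{-X}$ for $V^*$ in \eqref{eq:identity}. The result is an entire function of $X$ that vanishes for skew-adjoint $X$. So it vanishes for all $X$. Take $X=t_1b_1+\dots+t_nb_n$ and extract the coefficient of $t_1\cdots t_n$.

We get a linear combination of values $\Phi(X_0,\dots,X_n)$. Here $X_0$ begins with $g$, and $b_1,\dots,b_n$ are distributed among the arguments, each occurring once. Because of the matrix units, such a value is zero unless the $b_j$ occur in their natural order. In that case it equals $\phi(y_0,\dots,y_n)$, where $y_0,\dots,y_n$ arise by cutting $a_0a_1\cdots a_n$ into consecutive, possibly empty, pieces.

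If no piece is empty, then $y_j=a_j$ for all $j$. This term can only come from a set $J$ that contains $\{2,\dots,2p\}$. Since $|J|$ is even, $J=J_0$, and the coefficient of the term is $(-1)^p$. Consequently, there is a finite linear relation
\begin{equation}\label{eq:relation}
\phi(a_0,\dots,a_n)=\sum_\kappa\lambda_\kappa\,\psi_\kappa(y^\kappa_1,\dots,y^\kappa_{m_\kappa}),\qquad m_\kappa<m.
\end{equation}
Here $\psi_\kappa$ is obtained from $\phi$ by setting some arguments equal to $1$, the $y_i^\kappa$ are the non-empty pieces, and the $\lambda_\kappa$ do not depend on the $a_j$.

Apply the average \eqref{eq:average} with $\nu=\mu^{*j}$ to both sides of \eqref{eq:relation} and let $j\to\omega$. The left hand side does not change. On the right, the unitaries inside each piece cancel. So $\psi_\kappa$ is replaced by $\lim_{j\to\omega}(\psi_\kappa)_{\mu^{*j}}$. This is a central harmonic form with fewer than $m$ arguments, and it is tracial by induction. Therefore $\phi$ is tracial. The proof of the Liouville Theorem~\ref{the:Liouville} is complete.

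\section{Entire cocycles and traces}\label{sec:main}

\subsection{Algebras of type $\mathrm{II}_1$}

\begin{proof}[Proof of Theorem~\ref{the:Dixmier}]
Let $Z(M)$ be the centre of $M$ and let $E$ be the centre-valued trace. Choose a net $(\nu_\alpha)$ of asymptotically invariant, finitely supported probability measures on the abelian group $U(Z(M))$. All limits in this proof are pointwise, along ultrafilters chosen independently of $\psi$. The form $\psi':=\lim_\alpha\psi_{\nu_\alpha}$ is central for $Z(M)$.

By Proposition~\ref{pro:measure}, $M$ is the directed union of separable $C^*$-subalgebras $R$ that carry an averaging system $(R,R\cap Z(M),E,\mu_R)$. The restriction of $\lim_{j\to\omega}\psi'_{\mu_R^{*j}}$ to $R$ is central and harmonic. By Theorem~\ref{the:Liouville}, it is tracial. Hence
\[
\psi'':=\lim_R\,\lim_{j\to\omega}\psi'_{\mu_R^{*j}}
\]
satisfies $\psi''(a_1,\dots,a_m)=\psi''(E(a_1\cdots a_m),1,\dots,1)$ on all of $M$. Since $(\psi_\nu)_{\nu'}=\psi_{\nu*\nu'}$, we have $\psi''=\psi_\vartheta$ for the state
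\[
\vartheta(f):=\lim_R\,\lim_{j\to\omega}\,\lim_\alpha f(\nu_\alpha*\mu_R^{*j}).\qedhere
\]
\end{proof}

\subsection{Arbitrary $C^*$-algebras}

\begin{proof}[Proof of Theorem~\ref{the:main}]
Let $M:=A^{**}$. Suppose first that a bounded trace $\tau$ on $A$ is an entire coboundary. By Lemma~\ref{lem:normal}, so is its normal extension to $M$. Pull it back along the homomorphism $\C\to M$ given by a projection $e$. Then (E3) shows that $\tau(e)=0$. Since the projections span a dense subspace of $M$, we get $\tau=0$.

Now let $\phi$ be an even or odd entire cocycle on $A$. We must show that it is the sum of a bounded trace and a coboundary, the trace being zero in the odd case. Extend $\phi$ to $M$ by Lemma~\ref{lem:normal}. It suffices to prove the assertion on $M$ and to restrict the result to $A$. Decompose $M$ into a summand of type $\mathrm{II}_1$, a properly infinite summand, and a finite summand of type $\mathrm I$. By (E2), we may treat them separately.

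\textbf{Type $\mathrm{II}_1$.} Let $\vartheta$ be as in Theorem~\ref{the:Dixmier}. By Proposition~\ref{pro:homotopy}, $\phi$ is cohomologous to $\phi_\vartheta$. All components of $\phi_\vartheta$ are tracial, so Lemma~\ref{lem:tracial} applies.

\textbf{Properly infinite.} This case follows an idea of \cite{CS}. Choose isometries $s_1,s_2,\dots$ with orthogonal ranges. Let $\psi$ be an $m$-linear form. Let $\zeta_{ij}$, $i<m$, be independent uniformly distributed phases, and put $\zeta_{mj}:=\prod_{i<m}\overline{\zeta_{ij}}$. Then $\sum_{j\le N}\psi_{\delta_{s_j}}(a_1,\dots,a_m)$ is the expected value of
\[
\psi\Bigl(\sum_{j\le N}\zeta_{1j}\,s_ja_1s_j^*,\ \dots,\ \sum_{j\le N}\zeta_{mj}\,s_ja_ms_j^*\Bigr).
\]
The $i$th argument has norm $\|a_i\|$. Hence $\bigl\|\sum_{j\le N}\psi_{\delta_{s_j}}\bigr\|\le\|\psi\|$. So $\phi_\vartheta=0$ for the state
\[
\vartheta(f):=\lim_{N\to\omega}\frac1N\sum_{j\le N}f(\delta_{s_j}).
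\]
By Proposition~\ref{pro:homotopy}, $\phi$ is a coboundary.

\textbf{Finite of type $\mathrm I$.} This summand has the form $M_{\mathrm I}=\prod_k\mathbb M_k(Z_k)$ with abelian $Z_k$. The unital subalgebra $A_0$ generated by the $c_0$-direct sum of the $\mathbb M_k(Z_k)$ is nuclear and weakly dense. Its inclusion extends to a normal surjection $\pi\colon A_0^{**}\to M_{\mathrm I}$, which has a splitting homomorphism $\iota$. Since $\phi$ is separately normal, $\pi^*\phi$ is the normal extension of $\phi|_{A_0}$. By (E4) and Lemma~\ref{lem:normal}, $\pi^*\phi$ is the sum of a bounded trace and a coboundary. Hence so is $\phi=\iota^*\pi^*\phi$.
\end{proof}

\appendix

\section{Construction of the random walk}\label{app:measure}

The following construction adapts the method of Kaimanovich and Vershik \cite{KV}, in the form used for $C^*$-algebras by Hartman and Kalantar \cite{HK}.

\begin{proposition}\label{pro:measure}
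Let $M$ be a von Neumann algebra of type $\mathrm{II}_1$ with centre $Z(M)$ and centre-valued trace $E$. Each countable subset of $M$ lies in a separable unital $C^*$-subalgebra $R$ that carries an averaging system $(R,R\cap Z(M),E,\mu)$.
\end{proposition}

\begin{proof}
By Dixmier's approximation theorem \cite[Section 8.3]{KR}, $E(a)$ lies in the norm closed convex hull of the unitary conjugates of $a$, for all $a\in M$. Moreover, $M$ contains unital copies of all $\mathbb M_k$. By adjoining countably many elements countably often, we find a separable $R$ that contains the given set and has the following properties. It is invariant under $E$, it contains unital copies of all $\mathbb M_k$, and Dixmier's theorem holds in $R$ with unitaries from $R$.

Let $F\subset R\cap\ker E$ be finite and let $\epsilon>0$. Averaging the elements of $F$ one after the other, we get a finitely supported probability measure $\nu$ on $U(R)$ with
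\[
\Bigl\|\int sys^*\,d\nu(s)\Bigr\|\le\epsilon\qquad\text{for all }y\in F.
\]
We can make $\nu$ symmetric by convolving it on the left with its image under $s\mapsto s^*$.

Let $(y_i)$ be a dense sequence in the unit ball of $R\cap\ker E$. Let $(\lambda_l)_{l\ge1}$ enumerate the following measures: $\delta_1$; the measures $\frac12(\delta_u+\delta_{u^*})$ for $u$ in a countable dense subset of $U(R)$; and the uniform measures on the groups $\Gamma_k\subset\mathbb M_k\subset R$ of signed permutation matrices. Choose an increasing sequence $(n_l)$ with $(1-2^{1-l})^{n_l}\le1/l$.

We define symmetric, finitely supported probability measures $\nu_l$ by induction. Let $F_l$ be the finite set of all $wy_iw^*$, where $i\le l$ and $w$ is a product of at most $n_l$ elements from the supports of $\nu_1,\dots,\nu_{l-1}$. Choose $\nu$ as above for $F_l$ and $\epsilon=1/l$, and put
\[
\nu_l:=\Bigl(1-\frac1l\Bigr)\nu+\frac1l\,\lambda_l.
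\]
Finally, let $\mu:=\sum_{l\ge1}2^{-l}\nu_l$.

\textbf{(M1).} The first two conditions hold by construction. Since $\mu$ charges $1$, it has the form $\theta\delta_1+(1-\theta)\mu'$ with $0<\theta<1$. Thus $\mu^{*j}$ is a binomial mixture of the powers of $\mu'$. Hence $\|\mu^{*(j+1)}-\mu^{*j}\|_1\to0$.

\textbf{(M2).} We sample from $\mu$ by first choosing a level $l$ with probability $2^{-l}$ and then sampling from $\nu_l$. With probability at least $1-1/l$, a product of $n_l$ independent samples has a factor of level at least $l$. Condition on the position and level of the rightmost such factor, and on all other factors. The factors to its right conjugate $y_i$ into $F_l$, for $i\le l$. Since the sets $F_l$ increase, the average over the chosen factor then has norm at most $2/l$. Therefore
\[
\Bigl\|\int sy_is^*\,d\mu^{*j}(s)\Bigr\|\le\frac3l\qquad\text{for }i\le l\text{ and }j=n_l.
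\]
The left hand side is non-increasing in $j$, and (M2) follows.

\textbf{(M3).} Let $\lambda$ be the uniform measure on $\Gamma_k$. Schur orthogonality gives
\[
\int E(ry)\,r^*\,d\lambda(r)=\frac1k\sum_{i,j}E(e_{ij}y)\,e_{ji}.
\]
We have $\|E(e_{ij}y)\|=\|E(e_{ij}ye_{ii})\|\le\|y\|/k$, so this element has norm at most $\|y\|/k$. Since $E$ is tracial, it follows that
\[
\Bigl\|\int E(urva)\,(urv)^*\,d\lambda(r)\Bigr\|\le\frac{\|a\|}k\qquad\text{for all }u,v\in U(R).
\]
Now $\mu\ge\theta\lambda$ for some $\theta>0$. So, up to a remainder of mass $(1-\theta)^j$, the measure $\mu^{*j}$ is a mixture of measures $\delta_u*\lambda*\delta_v$. Hence
\[
\limsup_{j\to\infty}\Bigl\|\int E(sa)\,s^*\,d\mu^{*j}(s)\Bigr\|\le\frac{\|a\|}k.
\]
Since $k$ is arbitrary, (M3) follows.
\end{proof}

\end{document}
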